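\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{nota}[theorem]{Notation}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{eg}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}

\begin{document}

\title[Rigidity of partially hyperbolic actions]{Global rigidity of partially hyperbolic actions by semisimple Kazhdan groups and their lattices}
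\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a smooth volume preserving action of a noncompact simple Lie group with property (T), or of a lattice in it, on a closed manifold of any dimension. We show that the action is algebraic as soon as one element is partially hyperbolic, accessible and $2$-bunched. That is, the manifold is a double coset space $K\backslash H/\Lambda$ and the action is smoothly conjugate to an action by affine maps. No bunching is required when the center is one-dimensional. There is also a version for semisimple groups. The proof uses no higher rank abelian subgroup, so it applies to $\Sp(n,1)$ and $F_4^{-20}$ through the cocycle superrigidity theorem of Fisher and Hitchman.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper classifies volume preserving actions of semisimple groups and their lattices under a partial hyperbolicity hypothesis on a single element. The letter $M$ always denotes a closed connected $C^\infty$ manifold. Here is a special case of the result.

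\begin{coro}\label{cor:intro}
Let $\Gamma$ be a lattice in $\SL(n,\R)$, $n\ge3$, and let $\alpha$ be a volume preserving $C^\infty$ action of $\Gamma$ on $M$. Suppose that some $\alpha(\gamma_0)$ is partially hyperbolic and accessible, and that it is either $2$-bunched or has one-dimensional center.

Then $\alpha$ is $C^\infty$ conjugate to an action by affine maps on a double coset space $K\backslash H/\Lambda$.
\end{coro}

Nothing is assumed about the dimension or the topology of $M$, or about the other elements of $\Gamma$. Some dynamical hypothesis is needed, because Katok and Lewis constructed volume preserving actions that are not algebraic \cite{KL96}.

Two questions in the Zimmer program (see \cite[Problem 11]{Mar00}) motivate the paper.
\begin{enumerate}
\item Damjanovi\'c, Spatzier, Vinhage and Xu \cite{DSVX} classified the accessible volume preserving actions of a connected semisimple group, without compact or rank one factors, that are \emph{totally} partially hyperbolic. This means that a dense set of elements of a split Cartan subgroup is partially hyperbolic with a common center. Their theorem leaves open what follows from one element, and it does not treat lattices.
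\item Fisher and Hitchman \cite{FH06} extended cocycle superrigidity to $\Sp(n,1)$ and $F_4^{-20}$. They observed that smooth rigidity does not follow, since the available proofs of smoothness along dynamical foliations need higher rank abelian subgroups.
\end{enumerate}

Most earlier classification results concern actions with Anosov elements. On tori and nilmanifolds we mention Katok, Lewis and Zimmer \cite{KLZ}, Margulis and Qian \cite{MQ01}, and Brown, Rodriguez Hertz and Wang \cite{BRHW}. Lee and Sandfeldt \cite{LS24} treat partially hyperbolic lattice actions on $2$-step nilmanifolds.

When the manifold is not specified, there are results of Feres and Labourie \cite{FL98} and of Goetze and Spatzier \cite{GS99} under strong Anosov hypotheses. Lee \cite{Lee24} showed that one dominated splitting suffices for lattices in $\SL(n,\R)$, $\Sp(2n,\R)$ and $\mathrm{SO}(n,n)$ when $\dim M$ is the dimension of the defining representation. Lee and Maldonado \cite{LM26} recently classified volume preserving Anosov actions of higher rank lattices. The case of trivial center in Corollary \ref{cor:intro} is theirs. Rodriguez Hertz and Wang \cite{RHW26} study real-analytic actions that preserve an ergodic volume.

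Our starting point is the main idea of \cite{Lee24}, which develops an argument from \cite{KLZ}. In the measurable frame given by superrigidity, the translates of a dominated splitting are constant. They are also continuous. Lee deduces that finitely many translates form a configuration of subspaces that stays in one orbit of the general linear group, at every point of $M$. In his dimensions this gives a continuous projective frame. In higher dimensions it does not, since the configuration has a large stabilizer.

We use the orbit condition as a differential equation instead. Each translate is regular in certain directions for dynamical reasons. The orbit condition ties the translates together, and general position makes the resulting system elliptic. The splitting is therefore differentiable, and its linear holonomies control the remaining part of the frame.

\subsection{Statement of the main theorem}

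\begin{nota}\label{nota}
The following data are fixed throughout.
\begin{itemize}
\item $G$ is a connected linear semisimple Lie group with property (T) and no compact factors. So each simple factor has real rank at least $2$, or is locally isomorphic to $\Sp(n,1)$, $n\ge2$, or to $F_4^{-20}$. Passing to a finite cover, we take $G$ algebraically simply connected.
\item $\Gamma$ is either $G$ or a lattice in $G$.
\item $\alpha$ is a $C^\infty$ action of $\Gamma$ on $M$ that preserves a smooth volume, and $d=\dim M$.
\item $\gamma_0\in\Gamma$ and $f=\alpha(\gamma_0)$. The logarithm of the hyperbolic Jordan part of $\gamma_0$ is $a\in\fg$.
\end{itemize}
Choose a Weyl chamber whose closure contains $a$. Let $b$ be the largest value on $a$ of a simple restricted root. Let $\theta$ be the smallest value on $a$ of the highest restricted root of a simple factor. We call $\gamma_0$ \emph{balanced} if $\theta\ge b$. When $G$ is simple, every element is balanced.
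\end{nota}

Write $m(A)=\|A^{-1}\|^{-1}$. The diffeomorphism $f$ is \emph{partially hyperbolic} if there is a continuous invariant splitting $TM=E^s\oplus E^c\oplus E^u$, with $E^s,E^u\ne0$, such that for some Riemannian metric, at every point,
\[
\|Df|E^s\|<\min\{1,m(Df|E^c)\},\qquad \max\{1,\|Df|E^c\|\}<m(Df|E^u).
\]
It is \emph{$r$-bunched} if the metric can be chosen so that, in addition,
\begin{equation}\label{eq:bunch}
\|Df|E^s\|\,\|Df|E^c\|^r<m(Df|E^c),\qquad \|Df|E^c\|<m(Df|E^u)\,m(Df|E^c)^r .
\end{equation}
Terms involving $E^c$, and all of \eqref{eq:bunch}, are omitted when $E^c=0$. A $1$-bunched map is called \emph{center bunched}, as in \cite{BW10}. Center bunching follows from $2$-bunching, and it is automatic when $\dim E^c\le1$.

Let $W^s$ and $W^u$ be the foliations tangent to $E^s$ and $E^u$. We call the \emph{action} accessible if there is a countable set $\Sigma\subset\Gamma$ such that any two points are joined by finitely many arcs, each in a leaf of $\alpha(\gamma)W^s$ or $\alpha(\gamma)W^u$ with $\gamma\in\Sigma$. The case $\Sigma=\{e\}$ is the usual accessibility of $f$.

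\begin{eg}
Let $G$ be a subgroup of a simple Lie group $H$, and let $\Lambda<H$ be a cocompact lattice. A regular element of a split Cartan subgroup of $G$ acts on $H/\Lambda$ as an accessible partially hyperbolic map. It is isometric on its center, so it is $r$-bunched for every $r$. The adjoint action of $\SL(n,\Z)$ on $\mathbb T^{n^2-1}$ is accessible, although none of its elements is. These actions contain no Anosov diffeomorphism.
\end{eg}

\begin{theorem}[Main theorem]\label{thm:main}
In the setting of Notation \ref{nota}, suppose that $\gamma_0$ is balanced, that $f$ is partially hyperbolic and center bunched, and that the action is accessible. Suppose also that one of the following holds.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $f$ is $2$-bunched.
\item The center Lyapunov exponents of $f$ vanish almost everywhere.
\item $G$ has no nontrivial real representation of dimension at most $\dim E^c$.
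\item $\theta\ge2b$.
\end{enumerate}
Then $E^s$, $E^c$ and $E^u$ are $C^\infty$. Moreover, there are a $C^\infty$ Riemannian metric $\eta$ and a $C^\infty$ family of representations $\Phi_x\colon G\to\GL(T_xM)$ such that
\[
D\alpha(\gamma)=\Phi(\gamma)\,\kappa(\gamma)\qquad(\gamma\in\Gamma),
\]
where $\kappa$ is an action of $\Gamma$ on $TM$ that preserves $\eta$ and commutes with $\Phi(G)$.
\end{theorem}

\begin{rmk}
Condition (c) holds whenever $\dim E^c\le2$. Condition (d) holds for every element when the restricted root system is $BC_n$, $G_2$, $F_4$ or $E_8$. This includes $\Sp(n,1)$ and $F_4^{-20}$. In all these cases center bunching is enough.
\end{rmk}

\subsection{Global rigidity of the action}
A diffeomorphism of $H/\Lambda$ is \emph{affine} if it is induced by $x\mapsto hA(x)$, where $h\in H$ and $A$ is an automorphism of $H$ that preserves $\Lambda$.

\begin{theorem}\label{thm:global}
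Under the hypotheses of Theorem \ref{thm:main}, there are a simply connected Lie group $H$, a cocompact lattice $\Lambda<H$, a compact group $K$ of affine diffeomorphisms acting freely on $H/\Lambda$, and a $C^\infty$ diffeomorphism $M\cong K\backslash H/\Lambda$ with the following properties.
\begin{enumerate}
\item Every $\alpha(\gamma)$ is induced by an affine diffeomorphism of $H/\Lambda$.
\item On a finite index subgroup of $\Gamma$, the action $\alpha$ is induced by an affine action on $H/\Lambda$ that commutes with $K$.
\item If $\Gamma=G$, this affine action is by left translations.
\end{enumerate}
\end{theorem}

Corollary \ref{cor:intro} follows from cases (a) and (c). Following \cite{DSVX}, we call an action of $G$ \emph{Anosov} if some element of a split Cartan subgroup $A$ is partially hyperbolic, with center tangent to the orbits of the centralizer of $A$. The classification in \cite{DSVX} needs a dense set of such elements. For simple groups, one is enough.

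\begin{coro}\label{cor:anosov}
If $G$ is simple, every volume preserving $C^\infty$ Anosov action of $G$ satisfies the conclusions of Theorem \ref{thm:global}.
\end{coro}

We do not know how to remove bunching, or whether center bunching always suffices. When $G$ has a rank one factor, our results rest on the cocycle superrigidity theorem of \cite{FH06}, whose published account outlines the proof. In all other cases we use only Zimmer's theorem, in the form given in \cite{FM03}.

\subsection{Organization of the paper}
Section \ref{sec:pre} collects the results we quote. Section \ref{sec:aux} contains three lemmas on representations. Theorem \ref{thm:main} is proved in Section \ref{sec:main}. Theorem \ref{thm:global} and Corollary \ref{cor:anosov} are proved in Section \ref{sec:global}.

\section{Preliminaries}\label{sec:pre}

\subsection{Settings}\label{sec:settings}
We write $\gamma x$ for $\alpha(\gamma)x$ and $D\gamma$ for $D\alpha(\gamma)$. If $F$ is a subbundle of $TM$, then $\gamma F$ is its image under $D\gamma$.

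Representations of $G$ are finite dimensional, hence completely reducible. In a representation $\pi$, the operator $\pi(a)$ is diagonalizable over $\R$ and has trace zero on every submodule. Its $\lambda$-eigenspace is the sum of the generalized eigenspaces of $\pi(\gamma_0)$ for the eigenvalues of modulus $e^\lambda$.

There is an inner product for which $\pi(a)$ is symmetric and $\pi(G)$ is closed under transposition. The algebra generated by the $G$-conjugates of some symmetric operators is then closed under transposition, so it is semisimple.

We use the Borel density theorem \cite{Zim84} in two forms. A matrix coefficient of $G$ that vanishes on $\Gamma$ is zero, and a $\Gamma$-invariant subspace of a representation of $G$ is $G$-invariant.

\subsection{Cocycle superrigidity}

\begin{theorem}\label{thm:csr}
Let $\Gamma$ act smoothly on a compact manifold $N$, preserving a smooth volume, and put $V=\R^{\dim N}$. Up to a null set, $N$ is a finite disjoint union of invariant sets $N_j$ of positive measure with the following property. There are representations $\pi_j\colon G\to\GL(V)$, compact groups $K_j<\GL(V)$ centralizing $\pi_j(G)$, and a measurable frame $\sigma(x)\colon V\to T_xN$ such that, for each $\gamma\in\Gamma$ and almost every $x\in N_j$,
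\[
D_x\gamma\circ\sigma(x)=\sigma(\gamma x)\,\pi_j(\gamma)\,k(\gamma,x),\qquad k(\gamma,x)\in K_j .
\]
\end{theorem}

For ergodic actions this is \cite[Theorems 1.3 and 1.4]{FM03} when all factors have higher rank, and \cite[Theorems 1.3 and 1.4]{FH06} in general. The passage to nonergodic actions is in \cite{FMW}.

Almost every orbit of $\gamma_0$ returns, in both time directions, to a set on which $\sigma^{\pm1}$ is bounded. So at almost every $x\in N_j$ the Oseledets spaces of $\gamma_0$ are the images under $\sigma(x)$ of the eigenspaces of $\pi_j(a)$, and the exponents are the eigenvalues. The analogous statement holds for each conjugate of $\gamma_0$.

\subsection{H\"older regularity and orbits of vector fields}\label{sec:facts}
The bundles of a partially hyperbolic splitting of a $C^2$ diffeomorphism are H\"older continuous \cite{BP74,HPS}.

Fix a Schwartz function $\psi$ on $\R^d$ such that $\hat\psi$ is supported in $\{1/2\le|\xi|\le2\}$ and $\sum_{j\in\Z}\hat\psi(2^{-j}\xi)=1$ for $\xi\ne0$. Put $\psi_\rho=\rho^{-d}\psi(\cdot/\rho)$. We use the local Littlewood--Paley criterion. Let $u$ be bounded and continuous, and let $\nu>0$ be a noninteger. If $|\psi_\rho*u|\le C\rho^\nu$ on an open set for all small $\rho$, then $u$ is locally $C^\nu$ on that set.

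We also need a form of Sussmann's orbit theorem \cite{Sus73} for $C^1$ vector fields.

\begin{lem}\label{lem:orbit}
Suppose that the flows of a countable family of $C^1$ vector fields generate a group that is transitive on $M$. Let $y\in M$. There are a composition $\Psi_t=\phi^l_{t_l}\circ\dots\circ\phi^1_{t_1}$ of these flows and a $d$-dimensional affine disc $B\subset\R^l$ with the following property. For every $x$ near $y$, the map $t\mapsto\Psi_tx$ is a $C^1$ diffeomorphism from $B$ onto a neighborhood of $y$.
\end{lem}

\begin{proof}
Let $k$ be the largest rank attained by a map $t\mapsto\Psi_ty$. Appending further flows, we find $\Psi'$ and $t'$ such that this rank is attained at $t'$ and $\Psi'_{t'}y=y$. For any $\Psi$ and $t$, the map $(u',u)\mapsto\Psi_u\Psi'_{u'}y$ has constant rank $k$ near $(t',t)$. Hence the points $\Psi_uy$, for $u$ near $t$, lie in a $k$-dimensional $C^1$ submanifold. Countably many such submanifolds cover $M$, so $k=d$. Apply the inverse function theorem to $\Psi'$.
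\end{proof}

\section{Auxiliary lemmas on representations}\label{sec:aux}

In this section $\theta\ge b>0$. The \emph{spread} of a representation is the difference between the largest and smallest eigenvalues of $a$.

\begin{lem}\label{lem:gap}
In every real or complex representation of $\fg$, consecutive eigenvalues of $a$ differ by at most $b$. Every nontrivial representation has spread at least $\theta$.
\end{lem}

\begin{proof}
The algebra $\fg$ is generated by the centralizer of a split Cartan subalgebra and by the root spaces of the simple roots and their negatives. These shift eigenvalues of $a$ by at most $b$. A larger gap would therefore split the representation into two submodules, one on each side of the gap. They cannot both have trace zero.

In a nontrivial representation some simple factor acts faithfully. Its highest root vector shifts an eigenvalue by at least $\theta$.
\end{proof}

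A \emph{cut} of a representation $(\pi,V)$ is a decomposition $V=V^s\oplus V^c\oplus V^u$ into sums of eigenspaces of $\pi(a)$, in increasing order of eigenvalues, with negative eigenvalues on $V^s$ and positive eigenvalues on $V^u$.

\begin{lem}\label{lem:algebra}
Consider a cut such that every submodule contained in $V^c$ is trivial. Then the algebra $\cA_V$ generated by the $G$-conjugates of its three projections contains $\pi(G)$.
\end{lem}

\begin{proof}
The algebra $\cA_V$ is unital, semisimple and normalized by $G$. Its derivations are inner. So there is a Lie algebra homomorphism $\pi''\colon\fg\to\cA_V$ such that $\pi'=\pi-\pi''$ commutes with $\cA_V$. Then $\pi'$ is also a homomorphism, and it suffices to show that $\pi'=0$.

After complexifying, $V$ is a sum of spaces $V'\otimes V''$, where $V''$ is a simple $\cA_V$-module and $\pi'$ acts on $V'$. On such a summand the cut has the form $V'\otimes V''_*$, $*=s,c,u$, and each $V''_*$ is invariant under $\pi''(a)$.

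Suppose that at least two of the $V''_*$ are nonzero. The eigenvalues of $\pi(a)$ are sums of eigenvalues on $V'$ and on $V''$, and the pieces of the cut are ordered. So $\pi''(a)$ has a gap on $V''$ larger than the spread of $V'$. By Lemma \ref{lem:gap} that spread is less than $b\le\theta$, and $V'$ is trivial.

Otherwise the summand is a submodule that lies in one piece of the cut. That piece is $V^c$, by the trace condition. Hence the summand is trivial. It has spread zero, so $V'$ has spread zero and is trivial.
\end{proof}

The last lemma is a variant of the general position argument in \cite{Lee24}. It treats a covector and an endomorphism at the same time. Let $V^{\le}$ be the sum of the eigenspaces of $\pi(a)$ with eigenvalue at most $0$.

\begin{lem}\label{lem:general}
For every subspace $U\subset V$ there are $\gamma_1=e,\gamma_2,\dots,\gamma_p\in\Gamma$ with the following property. Suppose that $\xi\in V^*$ is nonzero, and that $B\in\End(V)$ fails to preserve some $\pi(g)U$, $g\in G$. Then for some $i$,
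\[
\xi|_{\pi(\gamma_i)V^{\le}}\ne0\quad\text{and}\quad B\,\pi(\gamma_i)U\not\subset\pi(\gamma_i)U .
\]
The same holds with $-a$ in place of $a$.
\end{lem}

\begin{proof}
The subspaces $\pi(g)V^\le$ span $V$. Otherwise $a$ would have only positive eigenvalues on a nonzero quotient module. So, with $\pi(g)$ in place of $\pi(\gamma_i)$, each of the two conditions holds wherever a certain nonzero matrix coefficient does not vanish. Since $G$ is connected, the product of these two analytic functions is a nonzero matrix coefficient. By Borel density it is nonzero at some $\gamma\in\Gamma$.

Let $\mathfrak l$ be the space of endomorphisms that preserve every $\pi(g)U$. The two conditions are open in $(\xi,B)$ and depend only on $B$ modulo $\mathfrak l$. The unit spheres of $V^*$ and $\End(V)/\mathfrak l$ are compact, so finitely many $\gamma$ suffice.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

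We assume the hypotheses of Theorem \ref{thm:main}. Apply Theorem \ref{thm:csr} to $M$, and denote the invariant sets by $M_j$. Since $f$ has nonzero exponents, $a\ne0$. Thus $\theta\ge b>0$.

The splitting of $f$ is dominated, so its bundles are sums of Oseledets spaces in increasing order. Hence each $\pi_j$ has a cut with
\begin{equation}\label{eq:compare}
E^*_x=\sigma(x)V^*_j\qquad\text{for almost every }x\in M_j,\quad *=s,c,u .
\end{equation}

The proof goes as follows. Section \ref{sec:center} checks the hypothesis of Lemma \ref{lem:algebra}. Section \ref{sec:cont} produces a continuous $\Phi$ and a measurable $\eta$. Section \ref{sec:reg} proves a regularity criterion, which shows that $E^s$ and $E^u$ are $C^1$. Section \ref{sec:metric} uses this to make $\eta$ continuous. In Section \ref{sec:smooth} the criterion is applied again and gives smoothness.

\subsection{Submodules of the center}\label{sec:center}

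\begin{lem}\label{lem:center}
Every submodule of $\pi_j$ contained in $V^c_j$ is trivial.
\end{lem}

\begin{proof}
In case (c) this is immediate. In case (b) it follows from Lemma \ref{lem:gap}.

In the other cases, suppose that there is a nontrivial such submodule. Let $-c_1$ and $c_2$ be the extreme eigenvalues of $a$ on $V_j^c$. Then $c_1+c_2\ge\theta$. Let $\chi_s$ be the largest eigenvalue on $V^s_j$ and $\chi_u$ the smallest on $V_j^u$. If $f$ is $r$-bunched, then \eqref{eq:bunch} and Lemma \ref{lem:gap} give
\[
rc_2<-c_1-\chi_s\le b,\qquad rc_1<\chi_u-c_2\le b .
\]
Adding these, we get $r\theta<2b$. With $r=2$ this contradicts $\theta\ge b$. With $r=1$ it contradicts (d).
\end{proof}

\subsection{Continuity of the superrigidity representation}\label{sec:cont}
Let $P^s_\gamma,P^c_\gamma,P^u_\gamma$ be the projections of the splitting $\gamma E^s\oplus\gamma E^c\oplus\gamma E^u$. Let $\cA$ be the real algebra that they generate, as $\gamma$ ranges over $\Gamma$, in the space of continuous sections of $\End(TM)$. The next proposition is Lee's comparison, carried out with projections.

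\begin{prop}\label{prop:cont}
The algebra $\cA$ is finite dimensional, and there is a homomorphism $\Phi\colon G\to\cA^\times$ with the following properties.
\begin{enumerate}
\item All the representations $\Phi_x$, $x\in M$, are isomorphic to one representation $(\pi,V)$.
\item The maps $\kappa(\gamma)=\Phi(\gamma)^{-1}D\gamma$ define an action on $TM$ that commutes with $\Phi(G)$. Each of them preserves, almost everywhere, one measurable Riemannian metric $\eta$.
\item At every $x$, the splitting $E^s_x\oplus E^c_x\oplus E^u_x$ is a cut of $\Phi_x$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $p_j^*$ be the projections of the cut of $\pi_j$. They commute with $K_j$. By \eqref{eq:compare},
\[
\sigma^{-1}P^*_\gamma\,\sigma=\pi_j(\gamma)\,p^*_j\,\pi_j(\gamma)^{-1}\qquad\text{almost everywhere on }M_j .
\]
So each $B\in\cA$ is almost everywhere equal on $M_j$, in the frame $\sigma$, to a constant $B_j$. Since $B$ is continuous and volume has full support, the homomorphism $B\mapsto(B_j)_j$ is injective. By Borel density its image is generated by the $G$-conjugates of the three operators $(p^*_j)_j$. Hence $\cA$ is finite dimensional, and it is semisimple by Section \ref{sec:settings}.

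The trace on $T_xM$ of a central id'empotent of $\cA$ is an integer that depends continuously on $x$. As $M$ is connected, all the $\cA$-modules $T_xM$ are isomorphic. They are therefore all faithful, and each single map $B\mapsto B_j$ is injective.

By Lemmas \ref{lem:algebra} and \ref{lem:center}, the image of $B\mapsto B_j$ contains $\pi_j(G)$. This defines homomorphisms $\Phi_j\colon G\to\cA^\times$. For $\gamma\in\Gamma$, conjugation by $\Phi_j(\gamma)$ sends $P^*_\delta$ to $P^*_{\gamma\delta}$. So it agrees on $\cA$ with conjugation by $D\gamma$, and it does not depend on $j$. By Borel density the same independence holds for all $g\in G$. Then $g\mapsto\Phi_j(g)^{-1}\Phi_{j'}(g)$ is a homomorphism into the center of $\cA^\times$. It is trivial because $G$ is perfect.

Let $\Phi$ be the common value of the $\Phi_j$. Then (1) holds, and $\kappa(\gamma)$ commutes with $\cA$. It follows that $\kappa$ is an action. In the frame $\sigma$ it is the cocycle $k$, so we may take for $\eta$ the image under $\sigma$ of a $K_j$-invariant inner product. Finally, $p_j^*$ is a polynomial in $\pi_j(a)$. By injectivity, $P^*_e$ is the same polynomial in $\Phi(a)$. This gives (3).
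\end{proof}

The maps $\kappa(\gamma)$ preserve the eigenbundles of $\Phi(a)$. So for any sum $F$ of these eigenbundles,
\begin{equation}\label{eq:translate}
\gamma F=\Phi(\gamma)F\qquad(\gamma\in\Gamma).
\end{equation}

\subsection{Regularity of the splitting}\label{sec:reg}
Let $F$ be $E^s$ or $E^s\oplus E^c$, and let $F'$ be the sum of the remaining bundles of the splitting. Let $T$ be the sum of the eigenbundles of $\Phi(a)$ with eigenvalue at most $0$. Note that $T\subset E^s\oplus E^c$. Put
\[
\lambda_n(x)=\frac{\|D_xf^n|F\|}{m(D_xf^n|F')},\qquad \mu_n(x)=\max\{1,\|D_xf^n|T\|\}.
\]

\begin{prop}\label{prop:reg}
Let $r\ge1$ be an integer. If $\lambda_n\mu_n^r\le Ce^{-cn}$ on $M$ for some $C,c>0$ and all $n\ge1$, then $F$ is $C^r$. The corresponding statement holds for $f^{-1}$, with $-a$ in place of $a$.
\end{prop}

For a single diffeomorphism, such an inequality controls $F$ only in the directions of $T$; compare the $C^r$ section theorem in \cite{HPS}. We pass from those directions to all directions by Fourier analysis, in the tradition of \cite{HK90,Jou88,FKS13}. The new point is that the ellipticity comes from the constraint among the translates of $F$.

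\begin{proof}
Let $U\subset V$ be the subspace that corresponds to $F$, and take $\gamma_1,\dots,\gamma_p$ from Lemma \ref{lem:general}. Put $F_i=\gamma_iF$ and $T_i=\gamma_iT$. Work in a small coordinate ball, over which $TM$ is identified with $\R^d$. By \eqref{eq:translate}, any $G$-isomorphism $V\to T_xM$ sends $\pi(\gamma_i)U$ to $F_i(x)$ and $\pi(\gamma_i)V^\le$ to $T_i(x)$. So the continuous map $(F_1,\dots,F_p)$ takes values in a single orbit of $\GL(d,\R)$ in a product of Grassmannians. Orbits of real algebraic actions are locally closed \cite[Chapter 3]{Zim84}, so this orbit is an embedded submanifold.

After shrinking the ball, we may use one chart of the orbit, and one chart of the Grassmannian for each $F_i$. Then
\[
F_i=\Theta_i\circ q,
\]
where $q$ takes values in $\R^N$ and the maps $\Theta_i$ are smooth. The map $q$ is exactly as regular as the tuple $(F_i)$. Put $\ell_i(x)=D\Theta_i(q(x))$. Every tangent vector to the orbit is induced by an endomorphism, so Lemma \ref{lem:general} says:
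\begin{equation}\label{eq:elliptic}
\text{if }\xi\ne0\text{ and }w\ne0,\text{ then }\ \xi|_{T_i(x)}\ne0\ \text{ and }\ \ell_i(x)w\ne0\ \text{ for some }i .
\end{equation}

We know that $F$ is $C^{\nu_0}$ for some $\nu_0\in(0,1)$. We will find $\epsilon>0$ with the following property. If $F$ is $C^\nu$ on $M$ for a noninteger $\nu\in[\nu_0,r)$, then $F$ is $C^{\nu'}$ for every noninteger $\nu'<\nu+\epsilon$. Finitely many applications prove the proposition.

So assume that $F$ is $C^\nu$. Then so are the $F_i$ and $q$. Below, polynomials have degree at most $r$. The constants $C$ may depend on $\nu$, but the exponents $A,A',\delta,\epsilon_1,\epsilon$ do not.

\smallskip\noindent
\emph{Step 1. There is $\epsilon_1>0$ such that, for every $x$, every small $R$ and every affine subspace $L$ parallel to $T_i(x)$, the restriction of $F_i$ to $L'=L\cap B(x,R)$ is within $CR^{\nu+\epsilon_1}$ of a polynomial.}

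We treat $i=1$. For the other indices replace $f$ by $\gamma_if\gamma_i^{-1}$. Let $\hat f$ be the diffeomorphism that $f$ induces on the Grassmann bundle. Choose $A$ such that, for $n\ge1$, the derivatives of $f^{\pm n}$ and $\hat f^{\pm n}$ up to order $r+1$ are at most $e^{An}$, and $\lambda_n\ge e^{-An}$. Let $n=\lfloor\delta\log(1/R)\rfloor$, where $\delta>0$ is small enough that $(2+\nu_0)A\delta<\nu_0$.

On $B(x,R)$ the derivative of $f^n$ differs from $D_xf^n$ by at most $Ce^{An}R$, which tends to $0$ with $R$. Since $L$ is parallel to $T(x)$,
\[
\operatorname{diam}f^n(L')\le C\mu_n(x)R .
\]
Let $\tilde F$ be the smooth local section given, in a chart, by the Taylor polynomial of $F$ of degree $\lfloor\nu\rfloor$ at a point of $f^n(L')$. It has bounded derivatives. On $f^n(L')$ it is within $C(\mu_n(x)R)^\nu$ of $F$.

The derivative of $\hat f^{-n}$ along the fiber, at the point $F(f^nx)$, is the graph transform. Its norm is at most $C\lambda_n(x)$. The values of $F$ and $\tilde F$ on $f^n(L')$ lie within $C(e^{An}R)^{\nu_0}$ of that point. At this distance the fiber derivative is at most
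\[
C\lambda_n(x)+Ce^{An}(e^{An}R)^{\nu_0}\le C\lambda_n(x),
\]
by the choice of $\delta$. Put $F^\sharp=\hat f^{-n}\circ\tilde F\circ f^n$. Since $F$ is invariant, on $L'$ we get
\[
|F-F^\sharp|\le C\lambda_n(x)\mu_n(x)^\nu R^\nu\le Ce^{-cn}R^\nu\le CR^{\nu+c\delta}.
\]
By the chain rule, the derivatives of $F^\sharp$ up to order $r+1$ are at most $Ce^{A'n}$ for some $A'$. Decrease $\delta$ so that $A'\delta\le1/2$. Then $F^\sharp$ is within $CR^{r+1/2}$ of a polynomial on $L'$. Take $\epsilon_1=\min\{c\delta,1/2\}$.

\smallskip\noindent
\emph{Step 2. Put $\epsilon=\min\{\epsilon_1,\nu_0\}$. With $x$ and $L'$ as above, the function $z\mapsto\ell_i(x)q(z)$ is within $CR^{\nu+\epsilon}$ of a polynomial on $L'$.}

Write $q=q_0+q_1$, where $q_0$ is the Taylor polynomial of $q$ at $x$ of degree $\lfloor\nu\rfloor$. On $B(x,R)$ we have $|q_1|\le CR^\nu$ and $|q_0-q(x)|\le CR$. Therefore
\[
F_i=\Theta_i(q_0+q_1)=\Theta_i(q_0)+\ell_i(x)q_1+O(R^{\nu+1}+R^{2\nu}).
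\]
The function $\Theta_i(q_0)$ has bounded derivatives, so it is within $CR^{r+1}$ of a polynomial. The function $\ell_i(x)q_0$ is a polynomial. Now apply Step 1.

\smallskip\noindent
\emph{Step 3. Conclusion.} Multiply $q$ by a cutoff to get a compactly supported $u$ that equals $q$ on a smaller ball. Let $x$ range over a compact subset of that ball, and abbreviate $\ell_i=\ell_i(x)$ and $T_i=T_i(x)$.

Let $\chi\colon\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,c_0]$ and to $1$ on $[2c_0,\infty)$. Put
\[
\chi_i(\xi)=\chi\bigl(\|\xi|_{T_i}\|^2/|\xi|^2\bigr),\qquad S(\xi)=\sum_i\chi_i(\xi)\,\ell_i^*\ell_i .
\]
By \eqref{eq:elliptic} and compactness, if $c_0>0$ is small then $S(\xi)$ is positive definite, uniformly in $x$ and $\xi\ne0$. Define matrix valued kernels $k_i$ by $\hat k_i=\hat\psi\,\chi_i\,S^{-1}\ell_i^*$. They are bounded in the Schwartz space uniformly in $x$, and $\sum_ik_i\ell_i=\psi\cdot\mathrm{Id}$. With $k_{i,\rho}=\rho^{-d}k_i(\cdot/\rho)$, we obtain
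\begin{equation}\label{eq:LP}
\psi_\rho*u(x)=\sum_i\int k_{i,\rho}(x-z)\,\ell_iu(z)\,dz .
\end{equation}
The function $\hat k_i$ vanishes near the annihilator of $T_i$. So the integral of $k_{i,\rho}$ against a polynomial, over any affine subspace parallel to $T_i$, is zero.

Fix a small $\epsilon'>0$ and let $R=\rho^{1-\epsilon'}$. Evaluate the $i$-th integral in \eqref{eq:LP} by slicing into affine subspaces $L$ parallel to $T_i$. If $L$ meets $B(x,R/2)$, subtract from $\ell_iu$ the polynomial of Step 2. This does not change the integral over $L$. The polynomial is bounded on $L'$, which contains a disc of radius $R/2$. Hence it is at most $C(1+|z-x|/R)^r$ on all of $L$.

The sets $L'$ now contribute at most $CR^{\nu+\epsilon}$ in total. Everything else lies in $\{|z-x|\ge R/2\}$. There the rapid decay of $k_i$ gives a contribution smaller than any power of $\rho$. Thus
\[
|\psi_\rho*u(x)|\le C\rho^{(1-\epsilon')(\nu+\epsilon)} .
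\]
Since $\epsilon'$ is arbitrary, the criterion of Section \ref{sec:facts} shows that $q$ is $C^{\nu'}$ for every noninteger $\nu'<\nu+\epsilon$. The same is then true of $F=F_1$.
\end{proof}

Take $F=E^s$. Domination gives $\lambda_n\le Ce^{-cn}$. Center bunching, with $T\subset E^s\oplus E^c$, gives $\lambda_n\|Df^n|T\|\le Ce^{-cn}$. The same holds for $E^u$ and $f^{-1}$. So Proposition \ref{prop:reg} yields the following.

\begin{coro}\label{cor:C1}
The bundles $E^s$ and $E^u$ are $C^1$.
\end{coro}

\subsection{Continuity of the invariant metric}\label{sec:metric}
We now run a Hopf argument. For fiber bunched cocycles, arguments of this kind appear in \cite{ASV,KS13}. The action $\kappa$ is not known to be fiber bunched, so we obtain its holonomies from Corollary \ref{cor:C1} instead.

The foliation $W^s$ is $C^1$ and has simply connected leaves. For $y\in W^s(x)$, its linear holonomy is an isomorphism $T_xM/E^s_x\to T_yM/E^s_y$. Identify $TM/E^s$ with $E^c\oplus E^u$, and extend the holonomy by zero on $E^s$. This gives maps $h^0_{x,y}\colon T_xM\to T_yM$ that are continuous in $(x,y)$ along local leaves, with
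\[
h^0_{x,x}=P^c_e+P^u_e,\qquad Df\circ h^0_{x,y}=h^0_{fx,fy}\circ Df .
\]

The space $\Hom(T_xM,T_yM)$ is a $G$-module through $\Phi$, isomorphic to $\End(V)$. Let $\av$ be its projection onto the $G$-invariant maps, along the nontrivial submodules. This projection lies in the image of the group algebra. So
\[
\av(B)=\sum_ic_i\,\Phi_y(g_i)\,B\,\Phi_x(g_i)^{-1}
\]
for finitely many $c_i\in\R$ and $g_i\in G$ that do not depend on $x$ and $y$.

The field $Z=\av(P^c_e+P^u_e)$ belongs to $\cA$ and commutes with $\Phi(G)$. We claim that it is invertible. Indeed, $Z_x$ preserves every irreducible submodule of $T_xM$, and its trace there is the trace of $P^c_e+P^u_e$. This trace is positive, because no nonzero submodule lies in $E^s_x$. Schur's lemma gives the claim. Define
\[
h_{x,y}=\av(h^0_{x,y})\,Z_x^{-1}.
\]
These maps commute with $\Phi$, are continuous along local leaves, and satisfy $h_{x,x}=\mathrm{Id}$. Recall that $Df=\Phi(\gamma_0)\kappa(\gamma_0)$, that $\av$ is unchanged by conjugation by $\Phi(\gamma_0)$, and that $\kappa$ commutes with $\cA$. It follows that
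\begin{equation}\label{eq:hol}
\kappa(\gamma_0)\circ h_{x,y}=h_{fx,fy}\circ\kappa(\gamma_0).
\end{equation}
In particular $h_{x,y}$ is invertible for all $y\in W^s(x)$.

Define $h_{x,y}$ along $W^u$ in the same way. Conjugating by $\kappa(\gamma)$ gives such maps along $\gamma W^s$ and $\gamma W^u$. We call all of them \emph{transports}.

\begin{prop}\label{prop:metric}
The metric $\eta$ agrees almost everywhere with a continuous metric. This metric is preserved by $\kappa(\Gamma)$ and by all transports.
\end{prop}

\begin{proof}
Choose increasing compact sets $L_k$, with union of full measure, on which $\eta$ is continuous. By the ergodic theorem there is a set $\Omega$ of full measure with two properties. Along the orbit of each $x\in\Omega$, the map $\kappa(\gamma_0)$ is an isometry. Also, for all large $k$, that orbit visits $L_k$ with forward frequency greater than $1/2$.

Let $x,y\in\Omega$ lie on one stable leaf. For some $k$, the points $f^nx$ and $f^ny$ both lie in $L_k$ for infinitely many $n$. Along these times the $\eta$-norms of $h_{f^nx,f^ny}$ and of its inverse tend to $1$. By \eqref{eq:hol}, $h_{x,y}$ is an $\eta$-isometry. The same argument applies to $W^u$, and hence to $\gamma W^s$ and $\gamma W^u$.

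For each of the foliations $\gamma W^s$ and $\gamma W^u$, $\gamma\in\Sigma$, choose finitely many $C^1$ vector fields that span its tangent bundle. By accessibility, Lemma \ref{lem:orbit} applies to this family. Fix $y\in M$, and take $\Psi_t$ and $B$ from that lemma. Composing the transports along the successive flow lines gives isomorphisms
\[
\hat\Psi_{t,x}\colon T_xM\to T_{\Psi_tx}M
\]
that are continuous in $(t,x)$. The flows preserve null sets. So for each $t$, and almost every $x$,
\begin{equation}\label{eq:push}
\eta(\Psi_tx)=(\hat\Psi_{t,x})_*\eta(x).
\end{equation}
By Fubini's theorem, there is a point $x$ near $y$ for which \eqref{eq:push} holds for almost every $t\in B$. The map $t\mapsto\Psi_tx$ is a $C^1$ chart around $y$, and the right side of \eqref{eq:push} is continuous in $t$. Hence $\eta$ agrees almost everywhere with a continuous metric near $y$, and therefore on $M$.

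By continuity, $\kappa(\Gamma)$ preserves this metric everywhere. The first part of the proof, with $\Omega=L_k=M$, shows that all transports are isometries.
\end{proof}

\subsection{Smoothness}\label{sec:smooth}
We have $Df^n=\Phi(\gamma_0^n)\kappa(\gamma_0^n)$, and now $\kappa$ preserves a continuous metric. So, up to uniform constants, $Df^n$ grows on each eigenbundle of $\Phi(a)$ as $\pi(\gamma_0)^n$ does on the corresponding eigenspace. Thus $\mu_n$ grows at most polynomially, while $\lambda_n$ decays exponentially for both choices of $F$.

Proposition \ref{prop:reg} now applies for every $r$, to $f$ and to $f^{-1}$. The bundles $E^s$, $E^s\oplus E^c$, $E^u$ and $E^c\oplus E^u$ are therefore $C^\infty$. Hence so are $E^c$, the generators of $\cA$, the maps $\Phi$ and $\kappa$, and the transports. Take the vector fields in the proof of Proposition \ref{prop:metric} to be $C^\infty$. Then \eqref{eq:push}, which now holds everywhere, shows that $\eta$ is $C^\infty$. This proves Theorem \ref{thm:main}. \qed

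\section{Global rigidity}\label{sec:global}

We prove Theorem \ref{thm:global} by finding a transitive Lie algebra of vector fields on a compact extension of $M$. A principal extension is also used in \cite{DSVX}. Our argument is short because the splitting is already known to be smooth.

\subsection{A compact extension}
Fix $x_0\in M$, and take $V=T_{x_0}M$ and $\pi=\Phi_{x_0}$. Let $\mathcal R$ be the set of all linear maps $V\to T_xM$, $x\in M$, that are finite compositions of transports, maps $\kappa(\gamma)$, and their inverses. They are isometries, and they intertwine $\pi$ with $\Phi_x$.

The elements of $\mathcal R$ over $x_0$ form a group. Let $K_1$ be its closure in the orthogonal group of $V$, and put $\cQ=\mathcal RK_1$. By accessibility, $\mathcal R$ meets every fiber of the frame bundle. The maps $\hat\Psi_{t,x}$ provide smooth local sections with values in $\mathcal R$. So $\cQ$ is a smooth compact principal $K_1$-bundle over $M$, and $\mathcal R$ is dense in it.

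Let $\Gamma$ act on $\cQ$ by $\gamma q=\kappa(\gamma)\circ q$. This action is smooth, covers $\alpha$, commutes with $K_1$, and preserves a smooth volume. Let $p\colon\cQ\to M$ be the projection, and let $\omega_q=q^{-1}\circ D_qp$ be the tautological $V$-valued form. From $D\alpha(\gamma)=\Phi(\gamma)\kappa(\gamma)$ we get
\begin{equation}\label{eq:taut}
\gamma^*\omega=\pi(\gamma)\,\omega .
\end{equation}

\begin{lem}\label{lem:const}
Every continuous $\Gamma$-equivariant map $\varphi$ from $\cQ$ to a representation of $G$ is constant.
\end{lem}

\begin{proof}
The vectors with bounded $\Gamma$-orbit form a submodule on which $a$ acts by zero. By Lemma \ref{lem:gap} this submodule is trivial. It contains the image of $\varphi$, so $\varphi$ is $\Gamma$-invariant.

By \eqref{eq:hol}, the points $q$ and $h_{x,y}q$ are forward asymptotic under $\gamma_0$ when $y\in W^s(x)$. They are backward asymptotic when $y\in W^u(x)$. So $\varphi$ is invariant under transports. It is therefore constant on the dense set $\mathcal R$.
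\end{proof}

\subsection{A Lie algebra of vector fields}
Call a finite dimensional $\Gamma$-invariant space of smooth vector fields on $\cQ$ \emph{admissible} if the action of $\Gamma$ on it extends to a representation of $G$. By Borel density, sums and brackets of admissible spaces are admissible. So the union $\fh$ of all admissible spaces is a Lie algebra.

It is normalized by $\Gamma$ and by $K_1$. It contains the fundamental vector fields of $K_1$, because these are $\Gamma$-invariant. We use them to identify the vertical bundle with $\cQ\times\mathfrak k_1$.

\begin{lem}\label{lem:free}
A field in $\fh$ that vanishes at one point vanishes identically.
\end{lem}

\begin{proof}
Let $W$ be admissible. The map $\cQ\to\Hom(W,V)$ that sends $q$ to $X\mapsto\omega_q(X)$ is equivariant by \eqref{eq:taut}. By Lemma \ref{lem:const} it is constant. Its kernel $W'$ is an admissible space of vertical fields. Evaluation gives an equivariant map $\cQ\to\Hom(W',\mathfrak k_1)$, which is also constant. The lemma follows.
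\end{proof}

\begin{lem}\label{lem:span}
For every $q\in\cQ$ and $\gamma\in\Gamma$, the space $\{D_qp\,X(q):X\in\fh\}$ contains the fibers of $\gamma E^s$ and $\gamma E^u$ at $p(q)$.
\end{lem}

\begin{proof}
Let $v\in V^s$, and let $q$ lie over $x$. Choose a curve $c$ in $W^s(x)$ with $c(0)=x$ and $c'(0)=qv$, and put
\[
X_v(q)=\frac{d}{dt}\Big|_{t=0}h_{x,c(t)}\circ q .
\]
This is a smooth vector field on $\cQ$, linear in $v$, with $\omega(X_v)=v$. By \eqref{eq:hol}, $(\gamma_0)_*X_v=X_{\pi(\gamma_0)v}$. So $X_v$ is exponentially contracted by $\gamma_0$. For $v\in V^u$, define $X_v$ in the same way. It is exponentially contracted by $\gamma_0^{-1}$.

Let $W$ be the span of all the fields $\gamma_*X_v$. By \eqref{eq:taut}, $\omega(\gamma_*X_v)$ is the constant $\pi(\gamma)v$. So $\omega$ defines a $\Gamma$-equivariant linear map $W\to V$. It suffices to show that this map is injective. Then $W$ is admissible by Borel density, and \eqref{eq:translate} gives the lemma.

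Suppose that $X\in W$ and $\omega(X)=0$, so that $X$ is vertical. Apply Theorem \ref{thm:csr} to $\cQ$. It makes almost every $T_q\cQ$ a $G$-module, and it describes the Oseledets spaces of the conjugates of $\gamma_0$ in terms of this module.

The vector $X(q)$ is a finite sum of vectors, each exponentially contracted by a conjugate of $\gamma_0^{\pm1}$. So it lies in the sum of the nontrivial irreducible submodules. On the other hand, a vertical vector has a bounded $\Gamma$-orbit. So $X(q)$ lies in the zero eigenspace of every $\Gamma$-conjugate of $a$. (Finitely many conjugates determine this intersection, so null sets cause no difficulty.) The intersection is a submodule, and it is trivial by Lemma \ref{lem:gap}. Hence $X=0$ almost everywhere, and so everywhere.
\end{proof}

\subsection{Smooth conjugacy}

\begin{proof}[Proof of Theorem \ref{thm:global}]
By Lemma \ref{lem:free}, $\fh$ is finite dimensional and spans a smooth integrable distribution of rank $\dim\fh$ on $\cQ$. This distribution is $K_1$-invariant and contains the vertical bundle. So it is the pullback of a smooth integrable distribution on $M$. By Lemma \ref{lem:span}, the leaves of the latter are saturated by all the foliations $\gamma W^s$ and $\gamma W^u$. By accessibility there is only one leaf. Thus $\dim\fh=\dim\cQ$.

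Let $\cQ_0$ be a component of $\cQ$. Since $\cQ_0$ is compact, $\fh$ integrates to an action of a simply connected Lie group $H$ on it. The action is transitive and has discrete stabilizers. So $\cQ_0=H/\Lambda$ for a cocompact lattice $\Lambda$, and $\fh$ consists of the generators of the left translations. A diffeomorphism of $H/\Lambda$ that normalizes $\fh$ is affine.

Let $K$ be the stabilizer of $\cQ_0$ in $K_1$. It acts freely by affine maps, and $M=K\backslash H/\Lambda$. For each $\gamma\in\Gamma$, the product of $\gamma$ with a suitable element of $K_1$ preserves $\cQ_0$. This product normalizes $\fh$ and covers $\alpha(\gamma)$, which proves (1). The stabilizer of $\cQ_0$ in $\Gamma$ has finite index and commutes with $K$, which proves (2).

If $\Gamma=G$, the generators of the action on $\cQ$ form a quotient of the adjoint representation. So they belong to $\fh$. This proves (3).
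\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:anosov}]
Let $\gamma_0\in A$ be the given element. The generators of the centralizer of $A$ span $E^c$ and are invariant under $f$. So $f$ is isometric on $E^c$ for a suitable metric, and it is $r$-bunched for every $r$.

The generators of the contracted horospherical subgroup of $\gamma_0$ are exponentially contracted by $Df$, so they lie in $E^s$. Those of the opposite horospherical subgroup lie in $E^u$. As $G$ is simple, these two subgroups generate $G$. Hence each accessibility class of $f$ is $G$-invariant, and in particular it is saturated by center leaves. By transversality each class is open, so $f$ is accessible. Theorem \ref{thm:global} applies.
\end{proof}

\end{document}
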